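\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[pro]{Definition}
\newtheorem{nota}[pro]{Notation}
\newtheorem{cond}[pro]{Condition}

\def\d{\delta}
\def\e{\epsilon}
\def\s{\sigma}
\def\k{\kappa}
\def\z{{\mathbb Z}}
\def\cP{{\mathcal P}}
\def\cC{{\mathcal C}}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inn}{int}
\def\qed{{\hspace{2mm}{\small $\diamondsuit$}}}
\def\pf{{\noindent{\bf Proof.\hspace{2mm}}}}

\begin{document}

\begin{center}
{\bf Quasiconvex Surface Subgroups In Hyperbolic Groups\\ Of Large Conformal Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} Let $G$ have a $\d$-hyperbolic Cayley graph whose $\d$-balls have at most $e^h$ vertices. The conformal dimension of $\partial G$ is then at most a constant times $h$. We prove that if it is at least a certain universal constant times $h/\log h$, then $G$ contains quasiconvex closed surface subgroups. These can be chosen to miss all conjugates of finitely many given cyclic subgroups, and so, for torsion-free $G$, to survive all long Dehn fillings along them.

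\section{Introduction}

Throughout, a {\it surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two. A Cayley graph is {\it $\d$-hyperbolic}, for an integer $\d\geq 1$, if its Gromov products satisfy $(x|z)\geq\min\{(x|y),(y|z)\}-\d$. The {\it conformal dimension} $\Confdim\partial G$ of a non-elementary hyperbolic group $G$ is the infimum of the dimensions of the Ahlfors regular metrics on $\partial G$ which are quasisymmetric to a visual metric. It is a quasi-isometry invariant. Given a finite set $\cC\subset G$ of elements of infinite order, we say that a subgroup {\it avoids} $\cC$ if it contains no conjugate of a nonzero power of an element of $\cC$. If $\cC$ is regarded as a set of cusps, a quasiconvex surface subgroup avoiding $\cC$ is the analogue of a closed quasi-Fuchsian surface, that is, one without accidental parabolics.

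Masters and Zhang \cite{MZ} found such surfaces in all cusped hyperbolic $3$-manifolds (see also \cite{BC,CF,KW}), and Kahn and Markovic \cite{KM} found them in closed ones. Behind these results stands Gromov's question of whether every one-ended hyperbolic group has a surface subgroup. The known positive answers rely on extra structure: an ambient Lie group \cite{KM,H}, a splitting as a graph of groups \cite{Ca,Wi}, or a random presentation \cite{CW}. For a general one-ended hyperbolic group, Bonk and Kleiner \cite{BK} construct quasi-isometrically embedded planes, but these need not be periodic. In this paper we obtain surface subgroups from coarse geometry alone.

\begin{thm}\label{main}
There is a universal constant $C_0$ with the following property. Let $G$ be a non-elementary hyperbolic group with a $\d$-hyperbolic Cayley graph whose balls of radius $\d$ have at most $e^h$ vertices, where $h\geq3$. If
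$$\Confdim\partial G\;\geq\; C_0\,\frac{h}{\log h},$$
then for every finite set $\cC$ of elements of infinite order, $G$ has a quasiconvex surface subgroup avoiding $\cC$.
\end{thm}

By enlarging $\cC$ repeatedly one gets infinitely many commensurability classes of such subgroups. The theorem has two immediate consequences.

\begin{cor}\label{filling}
Let $G$ be as in Theorem \ref{main} and torsion-free, and let $g_1,\dots,g_r$ generate pairwise non-conjugate maximal cyclic subgroups. Then a single surface subgroup of $G$ injects into $G/\langle\langle g_1^{n_1},\dots,g_r^{n_r}\rangle\rangle$ for all sufficiently large $n_1,\dots,n_r$.
\end{cor}

\begin{cor}\label{Lp}
The conclusion of Theorem \ref{main} holds if the hypothesis on $\partial G$ is replaced by the following one: for some $p\geq C_0h/\log h$, every affine isometric action of $G$ on an $L^p$-space has a fixed point.
\end{cor}

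The first holds because a relatively quasiconvex subgroup without parabolics injects into all sufficiently long fillings \cite[Section 4]{AGM}. The second holds because $G$ acts properly on an $L^p$-space for every $p>\Confdim\partial G$ \cite{Bo}.

One always has $\Confdim\partial G\leq Ch$ for a universal $C$ \cite{Co}. So our hypothesis is a strong one. Theorem \ref{main} does not settle Gromov's question, and it says nothing about groups of small conformal dimension such as $3$-manifold groups. The hypothesis is nevertheless generic. A random group at density $0<d<1/2$ with relators of length $l$ has $h=O(l)$, and by Mackay \cite{Ma} and Frost \cite{F} its conformal dimension is at least a constant times $l$. Thus at positive density the Calegari--Walker theorem \cite{CW}, that random groups contain surface subgroups, becomes a case of a deterministic statement. Calegari and Walker suggested that in a general group one should look for surfaces at the scale $\d$, and our surfaces are made of polygons whose sides have that length.

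To explain the proof, we recall the plan of \cite{MZ}. One first finds surfaces with boundary, then finds covers of them whose boundary degrees are compatible, and then glues these and certifies the result by local convexity. We have neither an initial supply of surfaces nor a notion of local convexity, and we replace both by estimates for a random walk.

In Section \ref{paths} the conformal dimension provides many short closed paths, each part of which says little about the position of the opposite part. In Section \ref{family} we turn these into a $G$-invariant family of polygons for which the walk ``choose a side, and pass to a random polygon with that side'' escapes quickly, unless it keeps circling a vertex. The main difficulty is then to build a {\it closed} surface, unbranched at both polygons and vertices, in which paths behave like this walk. We take a base surface with a system of disjoint curves through all its vertices (Section \ref{base}). We prescribe the polygons along these curves first, solve the remaining gluing equations by conditional independence, and kill the monodromy by unwrapping the curves (Section \ref{covers}). The Lov\'asz local lemma and the local-to-global principle finish the proof (Section \ref{final}). Solving gluing equations with an invariant measure, for graphs with curves attached, is an idea of Woodhouse \cite{Wo}, and certifying a randomly built surface by a local test goes back to \cite{KM,CW}.

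\section{Closed paths in groups of large conformal dimension}\label{paths}

Let $G$ be as in Theorem \ref{main}, and take the ball of radius $\d$ as a new generating set $S$. The new word metric is $\lceil d/\d\rceil$, so it is hyperbolic with a universal constant. Also $h$ may be replaced by $\max\{h,h_0\}$, for any universal $h_0$, at the price of enlarging $C_0$. Hence we may assume

\begin{cond}\label{normal}
We have $1\in S=S^{-1}$ and $|S|\leq e^h$. From now on $\d\geq1$ is a universal integer such that the Cayley graph $X$ is $\d$-hyperbolic and its geodesic triangles are $\d$-thin (points identified in the comparison tripod are within $\d$). The number $h$ exceeds a universal constant, large enough for all the estimates in Sections \ref{paths} and \ref{family}.
\end{cond}

\begin{nota}
The ball $B(r)$ about $1$ has at most $e^{hr}$ elements. Gromov products are based at $1$. Paths may repeat vertices. We fix a spanning tree of geodesics $[1,x]$, and put $[x,y]=x[1,x^{-1}y]$. The set of vertices on all geodesics from $x$ to $y$ is $I(x,y)$. Put
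$$q=\lfloor h^{1/300}\rfloor,\qquad k=2q,\qquad R=(k+3)\d .$$
A finite set $Z\subset G$ is {\it blocking} if for all $x_0,\dots,x_k\in G$ with $1\in I(x_0,x_k)$, it meets some $I(x_{i-1},x_i)$.
\end{nota}

The next lemma uses Frink's chain argument, in the manner of Bonk and Foertsch \cite{BF}.

\begin{lem}\label{block}
If $C_0$ is large enough, there is no blocking set with at most $e^{101\d h}$ elements.
\end{lem}

\pf Suppose $Z$ is one. Let $|\cdot|'$ be the word length for $S'=S\cup Z\cup Z^{-1}$, and put $r(x,y)=\max\{q^{-|z|'}:z\in I(x,y)\}$. Translating the blocking property to a point of $I(x_0,x_j)$ where this maximum is attained, we get
$$r(x_0,x_j)\leq q\max_i r(x_{i-1},x_i)\qquad\text{for }1\leq j\leq k.$$

We claim that every chain satisfies $r(x_0,x_j)\leq q\Sigma$, where $\Sigma=\sum_i r(x_{i-1},x_i)$. Starting at $x_0$, take alternately a longest (possibly empty) subchain of sum at most $\Sigma/q$ and one further step. This cuts the chain into at most $2q$ pieces. The endpoints of each piece have $r\leq\Sigma$, by induction on $j$ in the case of the subchains. The claim follows.

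By the Morse lemma, $r(x,y)$ is comparable to $q^{-(x|y)'}$, where $(x|y)'$ is the Gromov product for $S'$. So the infimum of chain sums defines a visual metric on $\partial G$ with base $q$ for the generating set $S'$. By \cite{Co} it is Ahlfors regular, of dimension at most $\log|S'|/\log q\leq102\d h/\log q$. For large $C_0$ this is less than $C_0h/\log h$. \qed

\begin{lem}\label{disjoint}
Let $M=\lceil e^{90\d h}\rceil$. There are pairwise disjoint paths $\gamma_1,\dots,\gamma_M$ of length at most $2kR$, with $\gamma_s$ running from $a_s$ to $b_s$, such that $(a_s|b_s)=0$, and the lengths $|a_s|$ and $|b_s|$ lie in $(2\d,R]$ and do not depend on $s$.
\end{lem}

\pf By the pigeonhole principle it suffices to find $R^2M$ paths, ignoring the independence of $s$. We find them one at a time, inside $B(2R)$. Let $Z$ be the $10\d$-neighborhood of the union of $\{1\}$ and all $[1,z]$ with $z$ on a path already found. Then $|Z|\leq e^{101\d h}$, so there is a chain $x_0,\dots,x_k$ with $1\in I(x_0,x_k)$ and every $I(x_{i-1},x_i)$ disjoint from $Z$. Let $x_i'$ be the point of $[1,x_i]$ at distance $\min\{|x_i|,R\}$ from $1$. The new path is the concatenation of the geodesics $[x_{i-1}',x_i']$. Only disjointness needs proof, so let $z$ lie on an earlier path.

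Suppose that $(x_i|z)>(x_{i-1}|z)+\d$. By hyperbolicity $(x_{i-1}|x_i)<(x_i|z)$. The point of $[1,x_i]$ at distance $(x_{i-1}|x_i)$ from $1$ is then within $\d$ of both $[x_{i-1},x_i]$ and $[1,z]$, contrary to the choice of the chain. The same holds with $i-1$ and $i$ exchanged. Since one of $(x_0|z)$ and $(x_k|z)$ is at most $\d$, we get $(x_i|z)\leq(k+1)\d$ for all $i$.

Now suppose that $z\in[x_{i-1}',x_i']$. If $(x_{i-1}|x_i)\geq R$, then $z$ is within $\d$ of $x_i'$, so $(x_i|z)\geq R-\d>(k+1)\d$. If $(x_{i-1}|x_i)<R$, then $x_{i-1}'$ and $x_i'$ are within $\d$ of $[x_{i-1},x_i]$, so $z$ is within $3\d$ of it. Both cases are impossible. \qed

\begin{pro}\label{loops}
There are an integer $\ell\leq h^{1/100}$, a division of $\z/\ell$ into four consecutive non-empty intervals $A_1,\dots,A_4$, and a list of at most $e^{111\d h}$ closed paths $(z_i)_{i\in\z/\ell}$ with the following property. Call $i$ and $j$ {\em opposite} if they lie in $A_1$ and $A_3$, or in $A_2$ and $A_4$. Then for opposite $i,j$ and every $g\in G$, a uniformly random member of the list satisfies
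$$\Pr(z_i^{-1}z_j=g)\leq e^{-20\d h}.$$
\end{pro}

\pf Let $\chi(y)$ be the number of $s$ with $y\in[1,a_s]$. Let $u_s$ be the first vertex of $[1,a_s]$ with $|u_s|>2\d$ and $\chi(u_s)\leq Me^{-32\d h}$. It exists because $\chi(a_s)=1$. Its predecessor either has length $2\d$ or has $\chi>Me^{-32\d h}$. So $u_s$ takes at most $e^h(e^{2\d h}+Re^{32\d h})\leq e^{34\d h}$ values. Define $v_s\in[1,b_s]$ in the same way.

Group the indices $s$ into blocks of size $\lceil e^{20\d h}\rceil$ on which $(u_s,v_s)$ is constant, discarding at most $M/2$ of them. For each ordered pair $(s,t)$ in a block, with common value $(u,v)$, form the closed path made of the following four parts: $\gamma_s$; the tree paths from $b_s$ to $v$ to $b_t$; the reverse of $\gamma_t$; and the tree paths from $a_t$ to $u$ to $a_s$. Pad $\gamma_s$ and $\gamma_t$ to length $2kR$, and each of the four tree paths to length $R$. This defines the list, the intervals, and $\ell=4kR+4R$.

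Let $i\in A_1$ and $j\in A_3$. Given $s$, at most one $t$ has $z_ig\in\gamma_t$. This gives the bound.

Let $i\in A_4$ and $j\in A_2$. We have $(u|v)=0$, $(u|z_i)>2\d$ and $(v|z_j)>2\d$, so $(z_i|z_j)\leq2\d$. If $z_i^{-1}z_j=g$, then $|g|\leq2R$ and $z_i^{-1}$ is within $10\d$ of a vertex of $[1,g]$. This leaves at most $(2R+1)e^{10\d h}$ values for $z_i$. Each of $s$ and $t$ is uniform on at least $M/2$ indices, and $\chi(z_i)\leq\chi(u)$. So each value has probability at most $2e^{-32\d h}$, and the bound follows. \qed

\section{Construction of a good family of polygons}\label{family}

\begin{defi}\label{good}
Let $p\geq4$. A {\it family of $p$-gons} consists of non-empty free $G$-sets $\cP$, $E_i$, $V_i$ ($i\in\z/p$) with finitely many orbits, and equivariant surjections $e_i:\cP\to E_i$ and $v_i:\cP\to V_i$, such that $v_i$ factors through $e_i$ and through $e_{i+1}$. Their elements are the {\it polygons}, {\it sides} and {\it vertices}. We write $n=n(\cP)=|\cP/G|$. The {\it degree} of a side is the number of polygons having it. The {\it size} of the $i$-th corner is the largest cardinality of a fiber of $v_i$.

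The $i$-th {\it link} is the bipartite graph with vertex set $E_i\sqcup E_{i+1}$ and edge set $\cP$. Each of its components lies over one point of $V_i$. So the components are finite and $G$ permutes them freely. On $\ell^2(\cP)$, let $T_i$ be averaging over the fibers of $e_i$, and let $\Pi_i$ be averaging over the components of the $i$-th link.

The family is {\it good} if for some prime $m\geq\max\{p,100\}$:

\noindent(1) every alternating product of $T_i$ and $T_{i+1}$ with at least $m/2$ factors has matrix entries between $1-\frac1{100m}$ and $1+\frac1{100m}$ times those of $\Pi_i$;

\noindent(2) the operators $T_iT_j$, for distinct non-adjacent $i,j$, and $T_{i+1}T_iT_{i-1}$, for all $i$, have norm at most $1/(100p^3m)$.
\end{defi}

This section is devoted to proving

\begin{thm}\label{exists}
The group $G$ has a good family of polygons.
\end{thm}

We begin with the family $\cP_0$ of pairs consisting of an element $g\in G$ and a member $(z_i)$ of the list in Proposition \ref{loops}. Its $i$-th side is $(gz_i,gz_{i+1})$, with {\it base point} $gz_i$, and its $i$-th vertex is $gz_{i+1}$. Every corner has size $n(\cP_0)$. We shall modify $\cP_0$ by discarding polygons, tagging sides, and deleting indices. So the sides will always be indexed by a cyclically ordered subset of $\z/\ell$, and will keep their base points. The base points of a polygon are within distance $\ell$ of each other.

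The following quantity keeps the polygons from collapsing. Let
$$\omega_{ij}(\cP)=\sup\ \frac1{n(\cP)}\sum_{P\in\cP/G}\ \sum_{c\in G}\min\{\lambda_i(e_iP,c),\lambda_j(e_jP,c)\},$$
where $\lambda_i$ ranges over the $G$-invariant functions $E_i\times G\to[0,1]$ with $\sum_c\lambda_i(e,c)\leq1$ for all $e$, and likewise $\lambda_j$. It measures how well two sides of a polygon can agree on a point of $G$. Let $\omega(\cP)$ be the maximum of $\omega_{ij}$ over opposite pairs.

\begin{lem}\label{omega}
$\omega(\cP_0)\leq e^{-2h}$.
\end{lem}

\pf Let $e\in E_i$ have base point $z$. For $y\in zB(\ell)$, let $\bar\lambda_i(e,y)$ be the sum of $\lambda_i(e,c)$ over those $c$ for which $y$ is within $2\d$ of a vertex of $[z,c]$. Then $\sum_y\bar\lambda_i(e,y)\leq e^{(2\d+1)h}$. Call $y$ {\it heavy} for $e$ if $\bar\lambda_i(e,y)\geq e^{-4h}$. As $E_i$ has at most $e^h$ orbits, $z^{-1}y$ takes at most $e^{(2\d+6)h}$ values on heavy pairs. Do the same for $j$.

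Let a polygon have base points $z_i,z_j$. For each $c$, some vertex of $[z_i,z_j]$ is within $2\d$ of vertices of both $[z_i,c]$ and $[z_j,c]$. So the inner sum in $\omega_{ij}$, which is at most $1$, is also at most
$$\sum_{y\in[z_i,z_j]}\min\{\bar\lambda_i(e_iP,y),\bar\lambda_j(e_jP,y)\}.$$
This is at most $(\ell+1)e^{-4h}$ unless some $y$ is heavy for both sides. In that case $z_i^{-1}z_j$ lies in a fixed set of $e^{(4\d+12)h}$ or fewer elements. By Proposition \ref{loops} this has probability at most $e^{-4h}$. \qed

\begin{nota}
For $i\neq j$ and a finite set $A\subset E_i\sqcup E_j$, let $\vol(A)$ be the sum of the degrees of its elements, and let $\inn(A)$ be the number of polygons whose $i$-th and $j$-th sides both lie in $A$. A non-empty $A$ is a {\it $\k$-trap} if $\inn(A)\geq\k\vol(A)$. The {\it mass} of a $G$-invariant set of sides is the sum of the degrees of orbit representatives. Put
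$$\k_1=e^{-h^{0.7}},\quad \k_2=h^{-16},\quad \k_3=\k_1^{1/10},\quad \eta=\frac1{10\ell^2},\quad \rho=\lceil h^{0.4}\rceil,\quad N=2|B(4\rho)| .$$
A {\it local trap} is a $\k_1$-trap whose base points lie in a ball of radius $4\rho$. At a corner of size $s$, a {\it small trap} is a $\k_2$-trap, for the two sides at that corner, which lies over one vertex and has volume at most $\k_3s$.
\end{nota}

\begin{lem}\label{level}
Let $f,g\geq0$ be finitely supported functions on $E_i$ and $E_j$, regarded as unit vectors in $\ell^2(\cP)$. If every set $A_t=\{f^2>t\}\sqcup\{g^2>t\}$, $t>0$, has $\inn(A_t)\leq\k\vol(A_t)$, then $\langle f,g\rangle\leq2\sqrt\k$.
\end{lem}

\pf Integrating over $t$ gives $\sum_{\cP}\min\{f^2,g^2\}\leq2\k$. Now sum the inequality $2fg\leq\sqrt\k(f^2+g^2)+\min\{f^2,g^2\}/\sqrt\k$. \qed

The next proof combines the usual proof of property A for hyperbolic groups \cite{Tu} with the random partitions of \cite{CKR}, estimated as in \cite{MN}.

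\begin{lem}\label{local}
Every $\k_1^{1/2}$-trap $A$ contains a local trap.
\end{lem}

\pf Choose $o\in G$ at distance at least $10\rho$ from the base points of $A$. For such a base point $x$ and $r\leq\rho$, let $\Phi(x,r)$ be the set of $y$ such that $y\in I(x',o)$ and $d(x',y)=3\rho$ for some $x'\in xB(r)$. This set is non-empty. It lies in $xB(4\rho)$ and within $\d$ of $[x,o]$, so it has at most $e^{3\d h}$ elements.

Let $J=\lfloor\rho/2\ell\rfloor$. Choose $r$ uniformly from $\{\ell,3\ell,\dots,(2J-1)\ell\}$, and order the union of all these sets uniformly at random. Partition the base points $x$ according to the first element of $\Phi(x,r)$. Each part lies in a ball of radius $4\rho$. If $d(x,x')\leq\ell$, then $\Phi(x,r)$ and $\Phi(x',r)$ both lie between $\Phi(x,r-\ell)$ and $\Phi(x,r+\ell)$. So $x$ and $x'$ are in the same part with probability at least the mean of $|\Phi(x,r-\ell)|/|\Phi(x,r+\ell)|$. The product of these $J$ ratios telescopes, so their mean is at least $e^{-3\d h/J}\geq\k_1^{1/2}$. Hence for some partition the parts $A'$ of $A$ satisfy $\sum\inn(A')\geq\k_1\sum\vol(A')$. \qed

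\medskip
Call a pair of non-adjacent indices {\it settled} if some invariant set of sides of mass less than $\eta n$ meets all its local traps. Call a corner {\it settled} if some such set meets all its small traps.

\begin{lem}\label{settle}
There is a family of $p$-gons, with $4\leq p\leq\ell$, in which every non-adjacent pair and every corner is settled, and every corner has size at most $e^{h^{1.5}}$.
\end{lem}

\pf Starting from $\cP_0$, we apply the following two moves for as long as possible.

{\bf Move 1.} Suppose that the non-adjacent pair $i,j$ is not settled. We choose local traps $A^1,A^2,\dots$ in succession. A side $e$ carries the {\it tag} $(g,r)$ if $e\in gA^r$, and it is {\it full} if it carries at least $N/2$ tags. Each new trap is chosen to contain no side which is already full. One trap adds at most $|B(4\rho)|=N/2$ tags to a side, so no side ever has more than $N$. The process stops, since there are finitely many orbits of sides. The full sides then meet every local trap, so they have mass at least $\eta n$.

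Let $\cP'$ consist of the pairs $(P,a)$, where $a$ is a tag carried by both $e_iP$ and $e_jP$. The $i$-th and $j$-th sides of $(P,a)$ are $(e_iP,a)$ and $(e_jP,a)$, and its other sides are those of $P$. Then
$$n(\cP')=\sum_r\inn(A^r)\geq\k_1\sum_r\vol(A^r)\geq\tfrac12\k_1\eta N\,n(\cP).$$
Given a function $\lambda'$ on the sides of $\cP'$, put $\lambda(e,c)=N^{-1}\sum_a\lambda'((e,a),c)$ for the indices $i,j$, and $\lambda=\lambda'$ for the others. Each $P$ has at most $N$ tags, and a sum of minima is at most the minimum of the sums. Hence
\begin{equation}\label{cost}
\omega(\cP')\leq\frac{2}{\k_1\eta}\,\omega(\cP).
\end{equation}
On the other hand $\omega_{ij}(\cP')=1$, since both sides can name the element $g$ of their common tag.

We check below that the right side of (\ref{cost}) is less than $1$. So $i$ and $j$ are not opposite, and they lie in the union of two consecutive intervals $A_r$. Delete the indices strictly between them in that union, and use the tag as the vertex between the sides $i$ and $j$. At least one index is deleted, and each of $A_1,\dots,A_4$ still contains one. The new corner has size at most $Nn(\cP)$. The number $n$ and the other sizes are multiplied by at most $N$.

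{\bf Move 2.} Suppose that a corner is not settled. The translates of a small trap lie over distinct vertices and so are disjoint. Choose a maximal invariant collection of disjoint small traps. Its union has mass at least $\eta n$. Keep only the polygons whose two sides at this corner lie in one member of the collection, and use that member as the new vertex. At least $\k_2\eta n$ orbits remain, so $\omega$ is multiplied by at most $1/(\k_2\eta)$. The size of this corner is multiplied by at most $\k_3$, and no size increases.

Move 1 occurs fewer than $\ell$ times. So sizes never exceed $n(\cP_0)N^\ell\leq e^{h^{1.5}}$. In an uninterrupted run of Moves 2, each corner is therefore treated at most $h^{1.5}/\log(1/\k_3)=10h^{0.8}$ times. So the process ends. At every stage the product of the factors by which $\omega$ can have grown, including that of the move in progress, is at most
$$\Big(\frac2{\k_1\eta}\Big)^{\ell}\Big(\frac1{\k_2\eta}\Big)^{10\ell^2h^{0.8}}\leq e^h.$$
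By Lemma \ref{omega}, the right side of (\ref{cost}) is indeed less than $1$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{exists}.}
Take the family $\cP$ of Lemma \ref{settle}. Discard all polygons having a side in one of the sets which settle the pairs and corners. There are at most $\ell^2$ such sets, so at most $n/10$ orbits are lost. Then repeat the following, equivariantly, for as long as possible.

\noindent(a) If the degree of a side has fallen below $1/(10\ell)$ of its degree in $\cP$, discard its remaining polygons.

\noindent(b) If a set $A$ of sides in a component of a current link has at most half of the current volume of that component, and fewer than $h^{-2}\vol(A)$ edges leave $A$ (volume again being current), discard those edges.

Rule (a) costs at most $n/10$ orbits in all. For (b), charge $h^{-2}$ to each half-edge at $A$. Whenever a half-edge is charged, the volume of its component is at least halved, so it is charged at most $2h^{1.5}$ times. There are at most $2\ell n$ orbits of half-edges, so (b) also costs at most $n/10$ orbits. A non-empty family $\cP^*$ remains, and we show that it is good. The operators below, and $\inn^*$ and $\vol^*$, refer to $\cP^*$. By (a), $\vol\leq10\ell\vol^*$ on sets of surviving sides. All the operators $T_i$ have nonnegative entries, so norms can be tested on nonnegative finitely supported functions.

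Let $i,j$ be non-adjacent. By Lemma \ref{local}, every finite set of surviving sides has $\inn^*\leq\k_1^{1/2}\vol\leq10\ell\k_1^{1/2}\vol^*$. Lemma \ref{level} gives
$$\|T_iT_j\|\leq2\sqrt{10\ell}\,\k_1^{1/4}\leq\k_3^2.$$

Next let $f=T_{i-1}f\geq0$, let $\Pi=\Pi_{i-1}$, and let $s$ be the size in $\cP$ of the corner between the sides $i-1$ and $i$. Let $f'$ equal $f$ where $f>\Pi f/(\k_2\k_3)$, and $0$ elsewhere. In each component of the link, $f'$ is supported on at most $\k_2\k_3s$ polygons. Consider a set $A$ in one component, whose $(i-1)$-th sides lie in the support of $f'$. If $\vol(A)\leq\k_3s$, then $\inn^*(A)\leq\k_2\vol(A)$ because $A$ is not a small trap. If $\vol(A)>\k_3s$, the same inequality holds because $\inn^*(A)\leq\k_2\k_3s$. Applying Lemma \ref{level} in each component gives $\|T_if'\|\leq2\sqrt{10\ell\k_2}\,\|f\|$. Also $f\leq f'+\Pi f/(\k_2\k_3)$, and $T_{i+1}T_i\Pi=T_{i+1}T_{i-1}\Pi$. Therefore
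$$\|T_{i+1}T_iT_{i-1}\|\leq2\sqrt{10\ell\k_2}+\k_3/\k_2\leq h^{-7}.$$
For a prime $m$ between $2h^6$ and $5h^6$, these two estimates give (2) of Definition \ref{good}.

By (b), every link component has conductance at least $h^{-2}$. Cheeger's inequality gives $\|T_iT_{i+1}-\Pi_i\|\leq1-h^{-4}/2$. An alternating product with at least $h^6$ factors thus differs from $\Pi_i$ by at most $e^{-h^2/5}$ in norm. The nonzero entries of $\Pi_i$ are at least $e^{-h^{1.5}}$, and (1) follows. \qed

\section{Construction of base surfaces and stars}\label{base}

In view of Theorem \ref{exists}, Theorem \ref{main} is reduced to the following statement, which makes no assumption on the boundary.

\begin{thm}\label{closing}
If a hyperbolic group has a good family of polygons, then it has a quasiconvex surface subgroup avoiding any given finite set $\cC$ of elements of infinite order.
\end{thm}

The rest of the paper proves this. Fix a good family, with its numbers $p$, $m$ and $n$. The letter $C$ denotes constants which may depend on $G$, $S$, the family and $\cC$, but not on the number $L$ introduced below.

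Tile $\mathbb H^2$ by regular $p$-gons with angles $\pi/m$, and let $W=\langle s_1,\dots,s_p\rangle$ be the reflection group. Each side of a tile has a {\it type} in $\z/p$, and each vertex lies on $2m$ tiles and $m$ walls. A {\it gallery} is a sequence of successively adjacent tiles, and its {\it word} lists the types of the sides crossed. The distance between tiles is the length of a minimal gallery. A minimal gallery crosses no wall twice, so at most $m+1$ consecutive tiles in it share a vertex.

Let $\psi$ map $W$ onto the dihedral group of $\z/m$ by sending $s_i$ to $x\mapsto2i-x$. These $p$ reflections are distinct. Since $m$ is prime, $\psi$ is well defined and is an isomorphism on each vertex stabilizer. Call a wall {\it blue} if $\psi$ sends its reflection to $x\mapsto-x$. Then {\it every vertex lies on exactly one blue wall, and every tile has at most one blue side}. The group $\Gamma=\ker\psi$ is torsion-free and preserves orientation. So $F_*=\mathbb H^2/\Gamma$ is a closed orientable surface, in which the blue walls become disjoint simple closed {\it blue curves}.

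\begin{lem}\label{basecover}
There is a constant $C_*$ such that for every integer $L\geq C_*$, the surface $F_*$ has a finite regular cover $F(L)$ with the following properties.

\noindent(1) Each blue curve of $F(L)$ covers its image with degree $L$.

\noindent(2) Distinct tiles of $\mathbb H^2$ at distance at most $L/C_*$ have distinct images in $F(L)$.

\noindent(3) Distinct blue walls which contain sides of tiles at distance at most $L/C_*$ have distinct images in $F(L)$.
\end{lem}

\pf The blue curves split $\Gamma$ as a graph of free groups with cyclic edge groups $\langle c\rangle$. Let $\Gamma_L$ be the quotient by all the $c^L$. For large $L$ it is a graph of Fuchsian groups with edge groups of order $L$, so it is residually finite.

In each free vertex group the relators $c^L$ satisfy $C'(1/6)$ for large $L$. By Greendlinger's lemma \cite[Chapter V]{LS}, no nontrivial element of length at most $L/2$ dies. Applying this to $[g,c]$, we see that an element $g\notin\langle c\rangle$ of length at most $L/C$ does not map into the image of $\langle c\rangle$. An element of $\Gamma$ of length $r$ has a reduced form whose syllables have length at most $Cr$. For $r\leq L/C$, with $C$ enlarged, this form stays reduced in $\Gamma_L$. So there is a finite quotient of $\Gamma$ in which each $c$ has order $L$ and no nontrivial element of length at most $L/C$ dies. Let $F(L)$ be the corresponding cover. Then (1) and (2) hold.

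For (3), by regularity we may assume that one of the tiles lies in a fixed fundamental domain of $\Gamma$. Suppose that the two walls have the same image. Let $c'$ generate the stabilizer of the first in $\Gamma$, and let $g\in\Gamma$ carry the first to the second. Both may be taken of length at most $CL/C_*$. In the finite quotient $g$ is a power of $c'$. So the nontrivial element $[g,c']$ dies, which is impossible for large $C_*$. \qed

\medskip
We shall label tiles by elements of $\cP/G$. The operator $T_i$ descends to a symmetric stochastic matrix $t_i$ on $\cP/G$, and each link component injects into $\cP/G$. Labels $x,y$ on tiles adjacent along a side of type $i$ are {\it compatible} if $t_i(x,y)>0$. For a gallery with word $i_1\cdots i_d$, the {\it Markov law} gives the labelling $(x_0,\dots,x_d)$ the probability $n^{-1}\prod_jt_{i_j}(x_{j-1},x_j)$. A {\it star} at a vertex is a labelling of the $2m$ tiles around it. Put $\zeta=1/(100m)$.

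\begin{lem}\label{star}
At each vertex $v$ there is a rational probability law $\nu_v$ on stars such that

\noindent(1) any three consecutive tiles have the Markov law;

\noindent(2) the law of any arc of at most $m+3$ consecutive tiles is between $1-9\zeta$ and $1+9\zeta$ times the Markov law.
\end{lem}

\pf Choose three disjoint pairs of adjacent tiles around $v$, so that each of the three gaps between them crosses at least $m/2$ sides. We only use stars $x=(x_j)_{j\in\z/2m}$ whose labels lie in one component of the appropriate link. Say that it has $s$ polygons. Consider the product of the matrices $t_i$ across the $r$-th gap, and write its entry at the labels of the two tiles bounding the gap as $(1+u_r)/s$. By Definition \ref{good}, $|u_r|\leq\zeta$. Also $u_r$ has mean zero in each of its two arguments. Put
$$\nu_v(x)=\frac sn\cdot\frac{1+u_1+u_2+u_3}{(1+u_1)(1+u_2)(1+u_3)}\prod_{j\in\z/2m}t_{i_j}(x_{j-1},x_j).$$

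Summing over the labels inside the second and third gaps replaces the matrices across them by $(1+u_2)(1+u_3)/s^2$. Summing next over the pair between these gaps, with its factor $t_i$, turns the numerator into $s(1+u_1)$. What remains is the Markov law on the first gap together with its two pairs. The same holds for the other gaps. So $\nu_v$ is a probability law satisfying (1).

For (2), the middle fraction is within $7\zeta$ of $1$. The complement of the arc crosses at least $m-2$ sides, so summing the product over its labels contributes a factor between $(1-\zeta)/s$ and $(1+\zeta)/s$. \qed

\begin{nota}\label{state}
Choose the laws $\nu_v$ invariantly under $\Gamma$. A {\it state} of a tile $\s$ is a choice of a star at each of its vertices. The law $\mu_\s$ on states is defined as follows. Label $\s$ uniformly. Label its $p$ neighbors independently, by one step of the matrices $t_i$. Then choose the stars independently, each from $\nu_v$ conditioned on the three labels already chosen at $v$.

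By Lemma \ref{star}(1), the two stars at the ends of a side $\e$ have the following law $\mu_\e$. The two tiles at $\e$ get the Markov law, and given their labels the two stars are independent, each distributed as its $\nu_v$ conditioned on these labels. In particular $\mu_\e$ is the same from both sides of $\e$.
\end{nota}

\begin{lem}\label{gallery}
Let $\s_0,\dots,\s_d$ be a minimal gallery. Choose a state of $\s_0$ from $\mu_{\s_0}$, and then successively a state of $\s_{j+1}$ from $\mu_{\s_{j+1}}$, conditioned to agree with the state of $\s_j$ at the two common vertices. The resulting labels $x_0,\dots,x_d$ of the tiles have law at most $(1+1/m)^d$ times the Markov law.
\end{lem}

\pf At time $j$, expose the labels which the $j$-th state gives to $\s_j$ and its neighbors. We claim that, given everything exposed up to time $j$, the stars of the $j$-th state are independent, and the star at $v$ has the law $\nu_v$ conditioned on the labels of an arc. This arc consists of the last consecutive tiles $\s_{j'},\dots,\s_j$ containing $v$, and one more tile at each end. Indeed, on passing to $\s_{j+1}$ we expose one further label in each of the two retained stars. The other $p-3$ new neighbors get independent Markov labels, and the new stars are chosen independently given exposed triples. So the claim follows by induction.

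The pair $(x_0,x_1)$ has the Markov law, and $x_0,\dots,x_{j+1}$ are known at time $j$. The label $x_{j+2}$ is either a fresh Markov label or extends an arc in a retained star. The extended arc has at most $m+3$ tiles. By Lemma \ref{star}(2), the conditional law of $x_{j+2}$ is at most $(1+9\zeta)/(1-9\zeta)\leq1+1/m$ times a Markov step. \qed

\section{Choosing the covers}\label{covers}

A tiled surface is {\it labelled} if its tiles have labels which are compatible across every side. A gallery in it is {\it minimal} if it lifts to a minimal gallery of $\mathbb H^2$. The goal of this section is

\begin{thm}\label{random}
There is an integer $b$ such that for every large prime $L$ there are a finite cover $F_1$ of $F_*$ and a random labelled $b$-sheeted cover $F_2\to F_1$, possibly disconnected, with the following properties. Put $D=\lfloor L/C_*\rfloor-2$, and consider minimal galleries in $F_1$ of length $d\leq D$.

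\noindent(1) The labels on a uniformly chosen lift of such a gallery have law at most $(1+1/m)^d$ times the Markov law.

\noindent(2) $F_2$ is a function of finitely many independent random variables. The labels on the lifts of such a gallery depend on at most $CL^2$ of them. For each variable there is a set of at most $CL$ tiles which meets every such gallery depending on it.
\end{thm}

\pf Let $F_0=F(L)$. We first make all the gluings over $F_0$ except those across blue sides.

{\bf Step 1.} Choose an integer $a$ such that every $a\mu_\e$ is integral. Give each vertex $v$ of $F_0$ a set of $a$ {\it strands}, each carrying a star, with frequencies $\nu_v$. For a tile $\s$, let $\hat\mu_\s$ be the following law on tuples of strands, one at each vertex of $\s$. Choose a state from $\mu_\s$, and then choose strands with those stars uniformly and independently. Define $\hat\mu_\e$ likewise.

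For each blue side $\e$, with ends $v$ and $w$, consider the bijections $\pi$ from the strands at $v$ to those at $w$ for which the stars of the pairs $(\xi,\pi\xi)$ have frequencies exactly $\mu_\e$. They exist by the choice of $a$. Let $\pi_\e$ be a uniformly random one, independently for different $\e$.

If $\s$ has no blue side, put $\mu^\pi_\s=\hat\mu_\s$. If it has the blue side $\e$, define $\mu^\pi_\s$ by choosing a uniform strand $\xi$ at $v$, taking $\pi_\e\xi$ at $w$, and choosing the other strands from $\hat\mu_\s$ conditioned on these two. We need two facts.

\noindent(i) The expectation of $\mu^\pi_\s$ is $\hat\mu_\s$.

\noindent(ii) For every value of $\pi_\e$, the marginal of $\mu_\s^\pi$ at the ends of a non-blue side $\e'$ is $\hat\mu_{\e'}$.

Fact (i) holds because the law of $\pi_\e$ is invariant under permuting strands with the same star. For (ii), the state has law $\mu_\s$ for every $\pi_\e$. This settles the case where $\e'$ is disjoint from $\e$. Suppose that $\e'$ joins $w$ to $u$. The strand at $w$ is uniform. The star at $u$ is chosen given three labels. Two of them belong to the star at $w$. Since $p\geq4$, the third lies on a tile containing neither $v$ nor $w$, so it is an independent Markov step. Hence the law of the strand at $u$, given those at $v$ and $w$, depends only on the star at $w$. This proves (ii).

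{\bf Step 2.} Only finitely many laws $\mu^\pi_\s$ can occur, independently of $L$, and they are rational. Let $b$ be a common denominator. Over each tile $\s$ take $b$ {\it sheets}, each carrying a tuple of strands, with frequencies $\mu_\s^\pi$. A sheet is labelled by the label which its stars give to $\s$. By (ii), across each non-blue side there are bijections of sheets which preserve the two strands at the ends of that side. Choose one uniformly, independently for different sides. To be precise, the variable of a side is a collection of uniform permutations, one for each pair of strands, and sheets are enumerated by a rule fixed in advance. These variables are then independent of the $\pi_\e$.

{\bf Step 3.} Fix a multiple $L_0\geq C_*$ of $b!$, and assume $L>L_0$. Let $F_1$ be the cover of $F_*$ given by $\pi_1F(L)\cap\pi_1F(L_0)$. Its degree over $F_0$ is bounded independently of $L$. Each of its blue curves covers a blue curve of $F_0$ with degree $L_0$. Pull back the strands, sheets and gluings to $F_1$.

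Consider a blue curve of $F_1$, with consecutive sides $\e_j$, where $\e_{j-1}$ and $\e_j$ meet at $v_j$. Let $\s_j$ and $\s_j'$ be the tiles to the left and right of $\e_j$. Passing around $v_j$ on the left crosses only non-blue sides. So it gives a bijection $\alpha_j$ from the sheets over $\s_{j-1}$ to those over $\s_j$, preserving the strand at $v_j$. On the right we get $\alpha_j'$ in the same way.

Over $\e_j$ the strand at either end determines the other, and each strand belongs to $b/a$ sheets on each side. Choose a uniformly random strand-preserving bijection $\beta_0$ from the sheets over $\s_0$ to those over $\s_0'$. This is a new independent variable for each blue curve of $F_1$. Put
$$\beta_j=\alpha_j'\,\beta_{j-1}\,\alpha_j^{-1}.$$
The product of the $\alpha_j$ around the curve is the $L_0$-th power of a permutation of $b$ sheets, so it is the identity. The same is true on the right. Thus the $\beta_j$ are consistently defined, and we use $\beta_j$ to glue across $\e_j$. The formula says that the monodromy around $v_j$ is trivial. Every vertex lies on exactly one blue curve, so we obtain an unbranched cover $F_2\to F_1$. Adjacent sheets share a star, so their labels are compatible.

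{\bf Step 4.} We prove (1). By Lemma \ref{basecover}, the gallery crosses distinct sides of $F_0$, and it crosses each blue curve of $F_1$ at most once. Given the variables of Steps 1 and 2, each $\beta_j$ is a uniform strand-preserving bijection. So given the $\pi_\e$, all the bijections used along the gallery are independent and uniform. The tuples of strands $\tau_0,\dots,\tau_d$ on a uniform lift, which agree at the two common vertices of consecutive tiles, therefore have conditional probability
$$\mu^\pi_{\s_0}(\tau_0)\prod_{j=1}^d\mu^\pi_{\s_j}(\tau_j\mid\text{the two strands shared with }\tau_{j-1}),$$
where $\s_0,\dots,\s_d$ now denotes the gallery.

If $\s_j$ is entered through a non-blue side, then by (ii) its factor is $\mu^\pi_{\s_j}(\tau_j)$ divided by a number which does not involve $\pi$. If it is entered through a blue side, then by definition $\mu^\pi$ may be replaced by $\hat\mu$ in its factor. If both tiles at a blue side of $F_0$ occur, then the gallery crosses that side, by minimality and Lemma \ref{basecover}(2). So each $\pi_\e$ appears in at most one factor. By (i), taking expectations replaces $\mu^\pi$ by $\hat\mu$ throughout. The states then have the law in Lemma \ref{gallery}, and (1) follows.

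For (2), a blue curve of $F_1$ has at most $CL$ sides. The $\beta_j$ along it depend only on its own variable and on those of the sides of tiles meeting it. The other gluings, and the labels, depend only on the variables of the sides of the tiles concerned. Finally, each side of $F_0$ has at most $C$ lifts to $F_1$. \qed

\section{Putting the pieces together}\label{final}

Fix an equivariant map $z:\cP\to G$. There is $\Lambda\geq1$ such that $d(zP,zP')\leq\Lambda$ whenever $P$ and $P'$ share a side. Compatible labels along a gallery lift to a sequence of polygons $P_0,\dots,P_d$, consecutive ones sharing a side of the prescribed type, and the lift is unique up to translation. Call $(zP_0)^{-1}zP_d$ the {\it displacement}. Let $w=i_1\cdots i_d$ be the word of the gallery, and put $T_w=T_{i_1}\cdots T_{i_d}$. Each fiber of $z$ has $n$ elements. So under the Markov law, for every finite $Y\subset G$,
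\begin{equation}\label{disp}
\Pr(\text{displacement}\in Y)=\frac1n\langle{\bf 1}_{z^{-1}(1)},T_w{\bf 1}_{z^{-1}(Y)}\rangle\leq\|T_w\|\,|Y|^{1/2}.
\end{equation}

\begin{lem}\label{words}
The sum of $\|T_w\|$ over the words $w$ of minimal galleries of length $d$ is at most $Ce^{-4d/m}$.
\end{lem}

\pf Call a word {\it alternating} if its letters lie in some set $\{i,i+1\}$. In $w$, consecutive letters differ and alternating subwords have length at most $m$. Cut $w$ from the left into shortest non-alternating blocks and an alternating remainder. A block is an alternating word followed by one letter. So it has length at most $m+1$, and there are at most $p^3m$ possible blocks. A block ends in two non-adjacent letters, or in $i-1,i,i+1$, or in the reverse of this. By Definition \ref{good}(2) and taking adjoints, its operator has norm at most $1/(100p^3m)$. Thus the words with $j$ blocks contribute at most $C\cdot100^{-j}$. Since $j\geq(d-m)/(m+1)$ and $m\geq100$, the lemma follows. \qed

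\medskip
\noindent{\bf Proof of Theorem \ref{closing}.}
Choose $\theta\in(0,1)$ with $|S|^\theta\leq e^{1/m}$. Let $Y_d$ be the set of elements $xg^jy$ with
$$x,y\in B(\theta d),\qquad g\in\cC\cup\{1\},\qquad |g^j|\leq(\Lambda+2)d.$$
Cyclic subgroups are undistorted, so $|Y_d|\leq Cd\,e^{2d/m}$. Let $K$ be a large number depending only on $\Lambda$ and $\theta$, to be fixed below. Apply Theorem \ref{random} with a large prime $L$.

For each minimal gallery in $F_1$ of length $d\in[D/K,D]$, consider the event that some lift of it has displacement in $Y_d$. By Theorem \ref{random}(1) and (\ref{disp}), its probability is at most
$$b\,e^{d/m}\|T_w\|\,|Y_d|^{1/2}\leq Cd\,e^{2d/m}\|T_w\|.$$
At most $d+1$ galleries with a given word contain a given tile. By Lemma \ref{words}, the events whose galleries contain a given tile have total probability at most $CL^3e^{-2D/(Km)}$. By Theorem \ref{random}(2), the events sharing a variable with a given event, itself included, have total probability at most
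$$CL^6e^{-2D/(Km)}.$$
Since $D$ grows linearly with $L$, this is less than $1/4$ for large $L$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with each event weighted by twice its probability, shows that for some choice of $F_2$ none of the events occurs.

Let $F$ be a component of this $F_2$. It is a closed orientable surface of genus at least two. Lift its labels to $\mathbb H^2$, choose a polygon representing the label of one tile, and extend this choice across sides. Around a vertex the chosen polygons stay in one link component, which injects into $\cP/G$. So the extension is well defined. Composing with $z$ gives a map $f$ from the tiles of $\mathbb H^2$ to $G$, equivariant under a homomorphism $\phi:\pi_1F\to G$. Since $Y_d\supset B(\theta d)$, every minimal gallery $(\s_j)$ satisfies
$$\theta\,(|i-j|-D/K)\;\leq\; d(f\s_i,f\s_j)\;\leq\;\Lambda|i-j|\qquad\text{for }|i-j|\leq D.$$

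Divide both the parameter and the metric of $X$ by $D/K$. For large $L$ the rescaled space is $1$-hyperbolic, and $(f\s_j)$ is a $K$-local quasigeodesic with constants depending only on $\Lambda$ and $\theta$. By the local-to-global theorem \cite[Chapter 3]{CDP}, if $K$ is large in terms of $\Lambda$ and $\theta$, it is a global quasigeodesic with constants depending only on $\Lambda$ and $\theta$. Hence $f$ is a quasi-isometric embedding. So $\phi$ has finite, hence trivial, kernel, and its image is quasiconvex. By the Morse lemma, in the original metric the image of each bi-infinite minimal gallery lies within $C_1D/K$ of a geodesic with the same endpoints, where $C_1$ depends only on $\Lambda$ and $\theta$. We also require $K\geq2C_1/\theta$.

Finally suppose that $\phi(\gamma)=xg^jx^{-1}$, with $g\in\cC$ and $j\neq0$. Take a bi-infinite minimal gallery joining the fixed points of $\gamma$. Its image has the same endpoints as the quasigeodesic $x\langle g\rangle$. So it lies within $C_1D/K+C$ of that coset, which is at most $\theta D$ for large $L$. A subgallery of length $D$ then has displacement in $Y_D$, contrary to the choice of $F_2$. Thus $\phi(\pi_1F)$ avoids $\cC$. \qed

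\medskip
Theorems \ref{exists} and \ref{closing} together give Theorem \ref{main}.

\begin{thebibliography}{AGM}
\small
\bibitem[AGM]{AGM} I. Agol, D. Groves and J. Manning, Residual finiteness, QCERF and fillings of hyperbolic groups, Geom. Topol. 13 (2009).
\bibitem[AS]{AS} N. Alon and J. Spencer, {\it The Probabilistic Method}, 4th edition, Wiley, 2016.
\bibitem[BC]{BC} M. Baker and D. Cooper, Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces, Algebr. Geom. Topol. 15 (2015).
\bibitem[BF]{BF} M. Bonk and T. Foertsch, Asymptotic upper curvature bounds in coarse geometry, Math. Z. 253 (2006).
\bibitem[BK]{BK} M. Bonk and B. Kleiner, Quasi-hyperbolic planes in hyperbolic groups, Proc. Amer. Math. Soc. 133 (2005).
\bibitem[Bo]{Bo} M. Bourdon, Cohomologie et actions isom\'etriques propres sur les espaces $L_p$, in {\it Geometry, Topology, and Dynamics in Negative Curvature}, Cambridge Univ. Press, 2016.
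\bibitem[Ca]{Ca} D. Calegari, Surface subgroups from homology, Geom. Topol. 12 (2008).
\bibitem[CW]{CW} D. Calegari and A. Walker, Random groups contain surface subgroups, J. Amer. Math. Soc. 28 (2015).
\bibitem[CKR]{CKR} G. Calinescu, H. Karloff and Y. Rabani, Approximation algorithms for the 0-extension problem, SIAM J. Comput. 34 (2005).
\bibitem[CF]{CF} D. Cooper and D. Futer, Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds, Geom. Topol. 23 (2019).
\bibitem[Co]{Co} M. Coornaert, Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov, Pacific J. Math. 159 (1993).
\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, {\it G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem[F]{F} J. Frost, Round trees and conformal dimension in random groups: low density to high density, arXiv:2204.05165.
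\bibitem[H]{H} U. Hamenst\"adt, Incompressible surfaces in rank one locally symmetric spaces, Geom. Funct. Anal. 25 (2015).
\bibitem[KM]{KM} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, Ann. of Math. 175 (2012).
\bibitem[KW]{KW} J. Kahn and A. Wright, Nearly Fuchsian surface subgroups of finite covolume Kleinian groups, Duke Math. J. 170 (2021).
\bibitem[LS]{LS} R. Lyndon and P. Schupp, {\it Combinatorial Group Theory}, Springer, 1977.
\bibitem[Ma]{Ma} J. Mackay, Conformal dimension via subcomplexes for small cancellation and random groups, Math. Ann. 364 (2016).
\bibitem[MZ]{MZ} J. Masters and X. Zhang, Quasi-Fuchsian surfaces in hyperbolic link complements, arXiv preprint, 2009.
\bibitem[MN]{MN} M. Mendel and A. Naor, Ramsey partitions and proximity data structures, J. Eur. Math. Soc. 9 (2007).
\bibitem[Tu]{Tu} J.-L. Tu, Remarks on Yu's ``property A'' for discrete metric spaces and groups, Bull. Soc. Math. France 129 (2001).
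\bibitem[Wi]{Wi} H. Wilton, Essential surfaces in graph pairs, J. Amer. Math. Soc. 31 (2018).
\bibitem[Wo]{Wo} D. Woodhouse, Revisiting Leighton's theorem with the Haar measure, arXiv:1806.08196.
\end{thebibliography}

\end{document}
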